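\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{hyp}{Hypothesis}
\renewcommand{\epsilon}{\varepsilon}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\sP{\mathsf P}\def\sQ{\mathsf Q}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title{Ulam's conjecture holds for almost every hyperbolic attractor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for almost every $C^\infty$ map in the sense of prevalence, Ulam's method on the standard cubic grids converges to the SRB measure of each hyperbolic attractor. The dimension is arbitrary, no noise is added, and the convergence holds along the full sequence of grids, with a rate. The same is true for every $C^\infty$ map in almost every system of coordinates. For partially hyperbolic attracting sets, all limits are Gibbs $u$-states. As applications, we treat mostly contracting systems and matrices assembled from finitely many test points.
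\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the most common way of computing the statistics of a chaotic map: cut the phase space into boxes, and replace the map by a Markov chain on the boxes.

To be specific, let $T$ be a map of $\T^d=\R^d/\Z^d$, and divide $\T^d$ into the $N^d$ standard cubes of side $1/N$, called \emph{cells}. The \emph{Ulam matrix} is
\begin{equation}\label{matrix}
p_{RR'}=\frac{\vol(R\cap T^{-1}R')}{\vol(R)},\qquad R,R'\text{ cells}.
\end{equation}
An \emph{Ulam measure of order $N$} is a probability measure with constant density on each cell, whose cell masses form a stationary vector of \eqref{matrix}. Do these measures approach the physical measure of $T$ as $N\to\infty$? If so, how fast? That they do is \emph{Ulam's conjecture} \cite{Ul}, in the form appropriate to singular measures \cite[\S3.4]{BK}.

For piecewise expanding maps there is a good theory, beginning with Li \cite{Li}; see \cite{BK,DZ}, and \cite{GLN} for recent work on Ulam's method for non-autonomous systems. Blank \cite{Bl} found a discontinuous interval map for which the method fails.

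For Anosov diffeomorphisms and hyperbolic attractors, the convergence theorems in the literature change either the partition or the operator. Froyland \cite{Fr} uses Markov partitions. Dellnitz and Junge \cite{DJ} add noise, refine the grid, and then remove the noise by stochastic stability \cite{Ki,Yo}. Blank, Keller and Liverani \cite{BKL} obtain a single limit on $\T^2$, with noise much larger than the cells. They also show that \eqref{matrix} can have spurious eigenvalues, and they list the unmodified scheme among their open questions. Crimmins and Froyland \cite{CF} prove convergence of Fourier schemes, and use Ulam's method as a non-rigorous comparison. Here we prove convergence of the unmodified scheme for almost every map.

Our starting point is the approach of Dragi\v cevi\'c and Sedro \cite{DS} to quenched statistical stability. They use a Lasota--Yorke inequality that is uniform over compositions of nearby hyperbolic maps, and they balance the error made in $n$ steps against exponential loss of memory. Ulam's chain is not a composition of smooth maps. We show, however, that a typical smooth map contains such a random composition within itself. Its own oscillations, on a spatial scale far above $1/N$, move points by many cells, and they act as independent perturbations until the chain returns near a place it has already visited.

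The meaning of ``almost every'' deserves a comment. We draw a smooth map once, independently of $N$, and then use its exact matrices \eqref{matrix}. The stationary vector depends on that map in an uncontrolled way, and it could concentrate on the few places where the grid produces a bias. Averaging over the map is therefore not enough. We need a concentration estimate that covers all stationary measures at once, and a bound on close returns that holds for every map under consideration.

Several tools are borrowed. The use of unvisited sites is standard for random walks in random environments, and the martingale decomposition is Gordin's \cite{Go}. Admissible pairs come from \cite{PS,Do}, and the replacement of iterates by Taylor polynomials follows the spirit of \cite{Yom}. Product measures on spaces of smooth maps are used in a similar way in \cite{KH}.

Section \ref{sec:main} states the main result, Theorem \ref{main}. Section \ref{sec:abs} proves the concentration estimate and the bound on returns, and Section \ref{sec:proof} combines them. Section \ref{sec:app} contains two applications, and Section \ref{sec:other} gives a polynomial rate in finite smoothness.

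\section{Main theorem}\label{sec:main}

Throughout, $\delta=1/N$. We write $|\cdot|$ for the maximum norm and for the associated distance on $\T^d$, so that balls are cubes. We put $\|f\|_{\Lip}=\|f\|_\infty+\Lip f$ and
\[W_1(\nu,\mu)=\sup\{|\nu(\phi)-\mu(\phi)|:\Lip\phi\le1\}.\]

\subsection{Attractors and admissible pairs}\label{facts}
Let $T:\T^d\to\T^d$ be smooth. A \emph{trapping region} is an open set $U$ such that $T(\overline U)\subset U$ and $T$ embeds a neighbourhood of $\overline U$. The attracting set $\Lambda=\bigcap_{n\ge0}T^n\overline U$ is \emph{partially hyperbolic} if it has a dominated splitting $E^{cs}\oplus E^u$ with $E^u$ uniformly expanded and of dimension $u\ge1$. A \emph{Gibbs $u$-state} is an invariant probability measure on $\Lambda$ with absolutely continuous conditional measures on the leaves tangent to $E^u$. These states form a compact convex set. If moreover $E^{cs}$ is uniformly contracted and $\Lambda$ is transitive, then $\Lambda$ is a \emph{hyperbolic attractor}. Its only Gibbs $u$-state is then its SRB measure.

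We recall four classical facts about a partially hyperbolic attracting set. For the first three, see \cite{PS,Do} and \cite[\S11.2]{BDV}, and \cite{Gou} for the adapted metric.

\smallskip\noindent\textbf{(F1)} There are a trapping region $V\subset U$ containing $\Lambda$, a Riemannian metric $\|\cdot\|_x$, a cone field $\mathcal C$ on $V$ around $E^u$, and constants $\lambda>1$, $\epsilon_0>0$ with the following properties. Call a map \emph{nearby} if it is $\epsilon_0$-close to $T$ in $C^2$. Every nearby map embeds $\overline V$ in $V$, preserves $\mathcal C$, and expands its vectors by at least $\lambda$. By domination, the norm of the derivative of any composition of nearby maps is uniformly comparable to its norm on any $u$-plane in $\mathcal C$.

\smallskip\noindent\textbf{(F2)} Let $F$ be a composition of nearby maps, and let $W\subset V$ be a flat $u$-disc tangent to $\mathcal C$. Then the second fundamental form of $F(W)$ is bounded by a uniform constant $K$. If $J$ is the Jacobian of $F|_W$, then $\log J\circ F^{-1}$ is $K$-Lipschitz along $F(W)$.

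\smallskip
Fix a small $\epsilon_1>0$. An \emph{admissible pair} $(W,f)$ consists of a $u$-disc $W\subset V$ and a Lipschitz function $f\ge0$ on it. The disc has intrinsic radius $3\epsilon_1$, is tangent to $\mathcal C$, and has second fundamental form at most $K$. The function is supported in the concentric disc of radius $2\epsilon_1$. For a continuous real function $\psi$, set
\[[\psi]=\sup\Big\{\int_W\psi f\,d\vol_W:\ (W,f)\text{ admissible},\ \|f\|_{\Lip}\le1\Big\}\ge0.\]

\noindent\textbf{(F3)} Start from admissible pairs of mass one and bounded Lipschitz norm, possibly varying with $k$, and average their first $k$ images. Every accumulation point as $k\to\infty$ is a Gibbs $u$-state. Consequently, if $\phi$ is continuous and $\phi^*$ is its largest integral over Gibbs $u$-states, then
\[\Big[\frac1k\sum_{i<k}\phi\circ T^i-\phi^*\Big]\longrightarrow0.\]

\noindent\textbf{(F4)} Let $\Lambda$ be a hyperbolic attractor with SRB measure $\mu$ and $q$ mixing components. Put $\phi_k=\frac1q\sum_{i<q}\phi\circ T^{k+i}$. There are $C$ and $\vartheta<1$ such that
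\[[\phi_k-\mu(\phi)]\le C\vartheta^k\Lip\phi.\]
This is a form of exponential decay of correlations \cite{Bo}. Indeed, stable holonomies and their Jacobians are H\"older, so $f\vol_W$ can be redistributed along local stable leaves into a measure with H\"older density with respect to $\mu$.

\smallskip
We denote by $\mathcal U_N$ the set of Ulam measures of order $N$ carried by $\overline U$. It is nonempty for large $N$, because the cells inside $U$ form a closed class for \eqref{matrix}.

\subsection{The measure on maps}\label{field}
Fix a smooth probability density $w$ supported in $[-1,1]^d$. Fix also a smooth function $\chi:\R^d\to[0,1]$, supported in $(-1,1)^d$ and equal to $1$ on $[-\frac23,\frac23]^d$. For large $j$, put
\[\sigma_j=2^{-j/2},\qquad \kappa_j=\frac1{8+\log\log j},\qquad M_j=\lceil2^{\kappa_jj}\rceil.\]
Let $a_{j,b}$, for $b\in(M_j^{-1}\Z/\Z)^d$, be independent random vectors with density $w$, and define
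\begin{equation}\label{g}
g=\sum_{j\ge j_0}g_j,\qquad g_j(x)=\sigma_j\sum_b a_{j,b}\,\chi\big(M_j(x-b)\big).
\end{equation}
We have $\|g_j\|_{C^r}\le C_r\sigma_jM_j^r$, which is summable for every $r$. Thus the law $\mathbb P$ of $g$ has compact support in $C^\infty(\T^d,\R^d)$. By increasing $j_0$ we can place this support in any given neighbourhood of $0$. We take $j_0$ so large that $\sum_j\|Dg_j\|_\infty\le\frac12$ for all values of the coefficients.

\begin{hyp}\label{hyp}
The map $T_0\in C^\infty(\T^d,\T^d)$ is arbitrary, $g$ has law $\mathbb P$, and $T$ is given by one of the formulas
\[\textup{(A)}\quad T=T_0+g,\qquad\qquad\textup{(B)}\quad T=(\Id+g)\circ T_0\circ(\Id+g)^{-1}.\]
\end{hyp}

The two cases have different meanings.
\begin{itemize}
\item In case (A), one compactly supported measure serves for every $T_0$. An almost sure property is then prevalent in the sense of \cite{HSY}, and in particular $C^\infty$-dense.
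\item In case (B), the dynamical system is the given one. Only the coordinates in which the grid is drawn are changed.
\end{itemize}

\begin{theorem}\label{main}
Under Hypothesis \ref{hyp}, the following holds for $\mathbb P$-almost every $g$, simultaneously for all trapping regions $U$ of $T$.
\begin{enumerate}
\item If $\Lambda$ is a hyperbolic attractor with SRB measure $\mu$, then for every $\alpha<1$ and all sufficiently large $N$,
\[\sup_{\nu\in\mathcal U_N}W_1(\nu,\mu)\le\exp\big(-(\log N)^\alpha\big).\]
\item If $\Lambda$ is partially hyperbolic, then every accumulation point of a sequence $\nu_N\in\mathcal U_N$ is a Gibbs $u$-state.
\end{enumerate}
\end{theorem}

\subsection{Examples}
\begin{example}
Let $T_0$ be a $C^\infty$ Anosov diffeomorphism of $\T^d$. In case \textup{(B)}, and in case \textup{(A)} with $j_0$ large, $T$ is again Anosov. Part \textup{(1)} applies with $U=\T^d$.
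\end{example}

\begin{example}
A bounded trapping region in $\R^d$ can be rescaled into the unit cube, and the map can be extended smoothly to $\T^d$. The theorem therefore covers Smale--Williams solenoids and Plykin attractors.
\end{example}

\section{Two abstract results}\label{sec:abs}

\subsection{Stationary measures in a frozen environment}
Let $a=(a_b)_{b\in\mathcal B}$ be a finite family of independent random variables. Let $\sP_a$ be a Markov kernel on $\T^d$ depending measurably on $a$, and let $\sQ$ be a nonrandom Markov kernel. We assume that:
\begin{itemize}
\item there is a measurable map $y\mapsto I(y)\subset\mathcal B$ such that $\sP_a(y,\cdot)$ depends only on $(a_b)_{b\in I(y)}$;
\item for some $\epsilon\ge0$ and all bounded measurable $v$,
\begin{equation}\label{TV}
\|\mathbb E\,\sP_av-\sQ v\|_\infty\le\epsilon\|v\|_\infty.
\end{equation}
\end{itemize}
Write $\mathbf P_{a,\nu}$ for the law of the chain $(Y_t)$ with kernel $\sP_a$ and initial distribution $\nu$, and set
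\[\omega_a(\nu)=\sup_{p\ge1}\mathbf P_{a,\nu}\big(I(Y_0)\cap I(Y_p)\ne\emptyset\big).\]

\begin{theorem}\label{frozen}
Fix a measurable $\phi:\T^d\to[-1,1]$, integers $n,L\ge1$, and numbers $D,\tau\ge1$. With probability at least $1-2DLe^{-\tau^2/2}$, every $\sP_a$-stationary probability measure $\nu\le D\vol$ satisfies
\[|\nu(\phi)-\nu(\sQ^n\phi)|\le n\Big(\frac{6\tau}{\sqrt L}+\epsilon+L\,\omega_a(\nu)\Big).\]
\end{theorem}

\begin{proof}
Put $v=\sum_{i<n}\sQ^i\phi$, so that $|v|\le n$ and $v-\sQ v=\phi-\sQ^n\phi$. Then
\[\Sigma:=\sum_{t<L}(\phi-\sQ^n\phi)(Y_t)=v(Y_0)-v(Y_L)+\sum_{t<L}\big(v(Y_{t+1})-\sQ v(Y_t)\big).\]
Call a time $t$ \emph{fresh} if $I(Y_t)$ is disjoint from $\bigcup_{s<t}I(Y_s)$. Let $\mathcal N$ be the number of times $0\le t<L$ that are not fresh.

We first let $a$ be random and start the chain from $\vol$, independently of $a$. For $J\subset\mathcal B$, restrict the law of $(Y_0,\dots,Y_t)$ under $\mathbf P_{a,\vol}$ to the event $\bigcup_{s<t}I(Y_s)=J$. This restriction depends only on $(a_b)_{b\in J}$. Hence, conditionally on such a path, the other variables keep their original joint law. At a fresh time, the conditional expectation of $v(Y_{t+1})$ given $Y_0,\dots,Y_t$ is therefore $(\mathbb E\,\sP_av)(Y_t)$, which is within $n\epsilon$ of $\sQ v(Y_t)$. At other times the discrepancy is at most $2n$.

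Subtracting these conditional expectations from $v(Y_{t+1})$ gives martingale differences bounded by $2n$. By Azuma's inequality \cite{Az}, the set of paths
\[\mathcal E=\big\{|\Sigma|>2n+2n\tau\sqrt L+nL\epsilon+2n\mathcal N\big\}\]
satisfies $\mathbb E\,\mathbf P_{a,\vol}(\mathcal E)\le2e^{-\tau^2/2}$. By Markov's inequality, $\mathbf P_{a,\vol}(\mathcal E)\le1/(DL)$ with the probability stated in the theorem.

Now fix such an $a$, and any stationary $\nu\le D\vol$. Then $\mathbf P_{a,\nu}(\mathcal E)\le1/L$. Stationarity gives
\[\mathbf E_{a,\nu}\Sigma=L\,\nu(\phi-\sQ^n\phi),\qquad \mathbf E_{a,\nu}\mathcal N\le\tfrac12L^2\omega_a(\nu).\]
Since $|\Sigma|\le2L$, we obtain
\[L|\nu(\phi-\sQ^n\phi)|\le2+2n+2n\tau\sqrt L+nL\epsilon+nL^2\omega_a(\nu).\]
Dividing by $L$ proves the theorem.
\end{proof}

\subsection{Close returns of Ulam's chain}\label{returns}
In this subsection $T$ is a fixed map with a partially hyperbolic attracting set, and constants may depend on $T$ and $U$. Put $\Gamma=2+\|DT\|_\infty$, and fix an integer $r$ such that
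\begin{equation}\label{r}
r\ge4,\qquad\lambda^{r/2}\ge3\Gamma.
\end{equation}
We use only that $T$ is $C^r$.

\emph{Ulam's chain} chooses $X_{t+1}$ uniformly in the cell containing $TX_t$. Its stationary measures are exactly the Ulam measures. For $\nu\in\mathcal U_N$, let $(X_t)_{t\in\Z}$ be the stationary chain, with law $\mathbf P_\nu$. It is a two-sided $\delta$-pseudo-orbit in $\overline U$. Hence it stays in any prescribed neighbourhood of $\Lambda$ once $N$ is large.

\begin{proposition}\label{rec}
There is $C$ such that, for all large $N$, all $\nu\in\mathcal U_N$, all $p\ge1$ and all $\rho\in[N^{-1/2},\frac12]$,
\[\mathbf P_\nu\big(|X_p-X_0|<\rho\big)\le3\rho^\beta,\qquad\text{where}\quad\beta=\exp\Big(-\Big(\frac{\log N}{|\log\rho|}\Big)^C\Big).\]
\end{proposition}

The idea is that the chain has many chances to spoil a return. When $u\ge2$, the norm of $DT^n$ need not have bounded distortion, and we use polynomial inequalities in its place.

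Lift $T$ to $\R^d$. Given $x\in V$ and $\xi=(\xi_1,\dots,\xi_n)\in(\R^d)^n$, define
\[F_0=x,\qquad F_j(\xi)=T(F_{j-1}(\xi))+\xi_j.\]
Let $\partial_i$ be the derivative in $\xi_i$, so that $\partial_iF_j=DT(F_{j-1})\cdots DT(F_i)$ for $i\le j$. Suppose that $|\xi|\le\epsilon_0$. Take a $u$-plane in the cone at $F_1$, and apply (F1) to its successive images. This gives the pointwise bounds
\begin{equation}\label{dom}
\|\partial_iF_j\|\le K_1\lambda^{-i-(n-j)}\|\partial_1F_n\|,\qquad\|DF_j\|\le K_1\lambda^{-(n-j)}\|\partial_1F_n\|
\end{equation}
for $1\le i\le j\le n$, where the second follows by summing the first. For a ball $B\subset\{|\xi|\le\epsilon_0\}$ of radius $s$, put
\[G(B)=s\sup_B\|\partial_1F_n\|.\]

\begin{lemma}\label{poly}
There are $G_0,C>0$, independent of $x$, $n$ and $B$, with the following property. If $G=G(B)\le G_0$, then for each $1\le j\le n$ there is a polynomial map $P_j$ of degree at most $C(\log s/\log G)^C$ such that
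\[s\sup_B\|DF_j-DP_j\|\le CG^2.\]
\end{lemma}

\begin{proof}
Fix $j$, and set $\ell_i=K_1\lambda^{-(j-i)}G$ for $1\le i\le j$. By \eqref{dom} and $\partial_iF_i=\Id$,
\[s\le s\sup_B\|DF_i\|\le\ell_i.\]
We construct $P_i$ along an increasing sequence of indices, starting with the affine map $P_1=F_1$. Each $P_i$ will agree with $F_i$ at the centre of $B$. Write $e_i=s\sup_B\|DF_i-DP_i\|$.

From an index $i<j$ we advance by
\[t=\min\Big\{j-i,\ \Big\lfloor\frac{|\log\ell_i|}{2\log\Gamma}\Big\rfloor\Big\},\qquad\text{so that}\quad\Gamma^t\le\ell_i^{-1/2}.\]
We have $F_{i+t}=\Psi(F_i,\xi_{i+1},\dots,\xi_{i+t})$, where $\Psi$ is the globally defined map that performs $t$ steps. In the maximum norm,
\[\|D\Psi\|\le\Gamma^t,\qquad\|D^k\Psi\|\le C\Gamma^{kt}\quad(2\le k\le r).\]
Indeed, by the chain rule and induction on $k$, the norm $b_t$ of the $k$-th derivative satisfies $b_{t+1}\le\Gamma b_t+C\Gamma^{kt}$.

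Let $\hat\Psi$ be the Taylor polynomial of $\Psi$ of degree $r-1$, at the point corresponding to the centre of $B$. Set $P_{i+t}=\hat\Psi(P_i,\xi_{i+1},\dots,\xi_{i+t})$. If $e_i\le\ell_i$, the argument of $\hat\Psi$ stays within $2\ell_i$ of the base point, and its derivative is at most $2\ell_i/s$. Moreover $|P_i-F_i|\le e_i$ on $B$. Hence, for small $G_0$,
\[e_{i+t}\le C_*(\Gamma^t\ell_i)^r+C\Gamma^{2t}\ell_ie_i+\Gamma^te_i\le C_*\ell_i^{r/2}+2\Gamma^te_i.\]
By \eqref{r}, $\ell_{i+t}^{r/2}\ge3\Gamma^t\ell_i^{r/2}$. It follows inductively that $e_i\le C_*\ell_i^{r/2}\le\ell_i$ at every index we reach. In particular $e_j\le CG^2$.

Each advance but the last multiplies $|\log\ell_i|$ by at most $1-\log\lambda/(4\log\Gamma)$. This quantity starts below $|\log s|$ and stays above $\frac12|\log G|$. So there are at most $1+C\log(2\log s/\log G)$ advances. Each multiplies the degree by less than $r$, which gives the bound on the degree.
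\end{proof}

We will use two inequalities for a vector-valued polynomial $P$ of degree at most $m$. They follow from the one-variable inequalities of Markov and Chebyshev \cite{Ri} by restriction to lines. On a ball of radius $s$ in $\R^d$,
\begin{equation}\label{markov}
s\sup\|DP\|\le dm^2\sup|P|.
\end{equation}
In any dimension, if $B'\subset B$ are balls whose radii have ratio at most $A$, then
\begin{equation}\label{cheb}
\sup_B|P|\le(4A)^m\sup_{B'}|P|.
\end{equation}

\begin{proof}[Proof of Proposition \ref{rec}]
Let $m\le(\log N/|\log\rho|)^C$ be a positive integer bounding the degree in Lemma \ref{poly} whenever $s\ge\delta/\Gamma$ and $G\le\rho^{1/2}$. Put $\theta=e^{-C_1m^2}$, where $C_1$ is a large constant. The constants $c$ and $C$ in Steps 1 and 2 do not depend on $C_1$.

We will have $\beta\le1/(8|\log\theta|)$, so the claim is trivial if $\rho>\theta^8$. Assume that $\rho\le\theta^8$. For $G\le\rho^{1/2}$, error terms of size $e^{Cm^2}G^2$ are then at most $\theta^3G$.

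For $t<p$, consider the maps $F_j$ with $x=X_t$ and $n=p-t$, on the ball $B=\{|\xi|\le2\delta\}$. The actual future of the chain corresponds to the point $\xi^*\in B$ given by $\xi^*_i=X_{t+i}-TX_{t+i-1}$. Set $G_t=G(B)$, which is a function of $X_t$. We have $G_{p-1}=2\delta<\rho^{3/4}$, and $G_t\to\infty$ uniformly as $t\to-\infty$. Call $t$ a \emph{trial time} if $\rho^{3/4}\le G_t\le\rho^{1/2}$.

\smallskip\noindent\emph{Step 1: there are many trial times.} We claim that
\begin{equation}\label{drop}
G_{t+1}\ge\theta\min\{G_t,\rho^{1/2}\}\qquad(t\le p-2).
\end{equation}
Let $B'\subset B$ be the ball of radius $\delta/\Gamma$ around $(\xi_1^*,0,\dots,0)$. For $\xi\in B'$, the sequence $X_{t+1},F_2(\xi),\dots,F_n(\xi)$ is a $\delta$-pseudo-orbit. Since $\|\partial_1F_n\|\le\Gamma\|\partial_2F_n\|$, we get $G(B')\le G_{t+1}$.

This proves \eqref{drop} if $G(B')\ge\rho^{1/2}$. Otherwise, by continuity, some ball $B''$ between $B'$ and $B$ has $G(B'')=G:=\min\{G_t,\rho^{1/2}\}$. Apply Lemma \ref{poly} on $B''$, and then \eqref{cheb} to $\partial_1P_n$. We find
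\[G-CG^2\le(8\Gamma)^m\big(2\Gamma\,G(B')+CG^2\big),\]
and \eqref{drop} follows.

Now apply \eqref{drop} repeatedly, starting from the last time at which $G_t>\rho^{1/2}$. Every path has at least
\begin{equation}\label{count}
\Big\lfloor\frac{|\log\rho|}{4|\log\theta|}\Big\rfloor\ge\frac{|\log\rho|}{8|\log\theta|}
\end{equation}
trial times.

\smallskip\noindent\emph{Step 2: at a trial time, the next jump can move the outcome.} Condition on $(X_s)_{s\le t}$, where $t$ is a trial time, and write $G=G_t$. Define
\[\Phi=F_n-F_{n-p}\quad\text{if }t<0,\qquad\Phi=F_n-X_0\quad\text{if }t\ge0,\]
with any lift of $X_0$. A return occurs exactly when $\Phi(\xi^*)$ is at distance less than $\rho$ from $\Z^d$. We may assume that this holds at some point of $B$, since otherwise a return is already impossible. By \eqref{dom}, $\Phi$ oscillates by at most $CG$ on $B$. So only one point $z\in\Z^d$ is relevant, and $|\Phi-z|\le CG$ on $B$.

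We have $\|\partial_1\Phi\|\ge c\|\partial_1F_n\|$ on $B$. This is clear for $t\ge0$. For $t<0$, the points $F_n$ and $F_{n-p}$ are $CG$-close on the torus, so the metrics at these points almost agree. For $v\in\mathcal C$, (F1) then gives
\[\|\partial_1F_{n-p}\,v\|_{F_n}\le\lambda^{-1/2}\|\partial_1F_n\,v\|_{F_n},\]
and the bound follows from the last assertion of (F1). Together with \eqref{dom}, it yields
\begin{equation}\label{Phi}
\|\partial_i\Phi\|\le C\lambda^{-i}\|\partial_1\Phi\|\ \text{ on }B,\qquad cG\le\delta\sup_B\|\partial_1\Phi\|\le CG.
\end{equation}

By Lemma \ref{poly}, there is a polynomial $P$ of degree at most $m$ with $\delta\|D\Phi-DP\|\le CG^2$ on $B$. Choose $(y_0,\zeta)\in B$, with $y_0\in\R^d$, at which $\|\partial_1\Phi\|$ is maximal. For $0\le\tau\le1$, put
\[h(\tau)=\delta\sup_{|y|\le2\delta}\|\partial_1P(y,\tau\zeta)\|.\]
By \eqref{Phi}, $h(1)\ge cG-CG^2$ and
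\[\Big|\frac{d}{d\tau}P(y,\tau\zeta)\Big|\le C\big(h(\tau)+G^2\big)\qquad(|y|\le2\delta).\]
Apply \eqref{markov} to this polynomial in $y$, and integrate in $\tau$. We get
\[h(\tau)\le h(0)+Cm^2\int_0^\tau(h+G^2).\]
Gronwall's inequality now gives $h(0)\ge e^{-Cm^2}G$.

The jump $\xi_1^*$ is uniformly distributed on a cube $R\subset\{|y|\le2\delta\}$ of side $\delta$. By \eqref{markov} and \eqref{cheb}, the oscillation of $P(\cdot,0)$ on $R$ is at least $c\,m^{-2}16^{-m}h(0)$. The oscillation of $\Phi-P$ is at most $CG^2$. Since $C_1$ is large, there is $y\in R$ with
\[|\Phi(y,0)-z|>\theta G.\]
This condition is open, so $y$ can be chosen as a measurable function of the past.

\smallskip\noindent\emph{Step 3: repeated trials.} Suppose that $|\xi_1^*-y|\le\eta\delta$, and that $|\xi^*_i|\le\eta\delta$ for $2\le i\le k$. By \eqref{Phi},
\[|\Phi(\xi^*)-\Phi(y,0)|\le CG(\eta+\lambda^{-k}).\]
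Take $\eta=c\theta$ and $k=\lceil C|\log\theta|\rceil$, so that the right side is at most $\theta G/2$. Then $|\Phi(\xi^*)-z|>\theta\rho^{3/4}/2\ge\rho$, and no return occurs.

A ball of radius $\eta\delta$ centred at a point of a cell contains at least a proportion $\eta^d$ of that cell. Thus the $k$ conditions above hold with conditional probability at least $\eta^{dk}$.

Select trial times successively, each time taking the first one that is at least $k$ steps after its predecessor. These are stopping times, and by \eqref{count} there are at least $|\log\rho|/(8k|\log\theta|)$ of them. A return must survive all these trials. Its probability is therefore at most $\rho^{\beta'}$, where
\[\beta'=\frac{\eta^{dk}}{8k|\log\theta|}\ge e^{-Cm^4}.\]
As $\log N/|\log\rho|\ge2$, the bound on $m$ gives $\beta'\ge\beta$, provided that the constant in the statement is large enough.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

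We begin with a Lasota--Yorke inequality for arbitrary compositions of nearby maps. It plays the part that the anisotropic estimates play in \cite{DS}. Keep the notation of Subsection \ref{facts}, and fix a neighbourhood $V_0$ of $\Lambda$ with $\overline{V_0}\subset V$. We take $\epsilon_1$ small in terms of $V_0$.

\begin{lemma}\label{LY}
There is $K_0$ such that, for every composition $F$ of $n$ nearby maps, every Lipschitz probability density $f$ supported in $V_0$, and every continuous $\psi$,
\[\int\psi\circ F\cdot f\,d\vol\le K_0\big(1+\lambda^{-n}\|f\|_{\Lip}\big)[\psi].\]
\end{lemma}

\begin{proof}
Use a fixed partition of unity, and foliate a neighbourhood of each piece by parallel flat discs tangent to $\mathcal C$. By Fubini's theorem, it suffices to treat a Lipschitz function $f\ge0$ on one such disc $W$, supported at distance more than $3\epsilon_1$ from $\partial W$.

The image of $f\vol_W$ has density $f'=(f/J)\circ F^{-1}$ on $F(W)$. Choose a maximal $\epsilon_1$-separated subset of its support, for the intrinsic distance. Let $W_i$ be the discs of radius $3\epsilon_1$ around these points. They lie in $F(W)$ by expansion, and they have bounded overlap by (F2). A uniformly Lipschitz partition of unity gives $f'=\sum f_i$, with each $(W_i,f_i)$ admissible.

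By (F2), $1/J\le C\vol_W(F^{-1}W_i)$ on $F^{-1}W_i$. Since $F^{-1}$ contracts $W_i$ by $\lambda^{-n}$,
\[\|f_i\|_{\Lip}\le C\int_{F^{-1}W_i}\big(f+\lambda^{-n}\Lip f\big)\,d\vol_W.\]
It remains to sum the inequalities $\int\psi f_i\le\|f_i\|_{\Lip}[\psi]$ and to integrate over $W$.
\end{proof}

Next we identify the random composition behind Ulam's chain. Write $T=H\circ S\circ H^{-1}$, where
\[(H,S)=(\Id,\,T_0+g)\ \text{ in case (A)},\qquad(H,S)=(\Id+g,\,T_0)\ \text{ in case (B)}.\]
Given a large $N$, choose $j$ with $2^j\le N<2^{j+1}$, and put $M=M_j$ and $\sigma=\sigma_j$. Then
\begin{equation}\label{scales}
\delta/\sigma\le N^{-1/2},\qquad\|g_j\|_{C^2}\le CN^{-1/4},\qquad2\delta\le1/M.
\end{equation}
Condition on all $g_i$ with $i\ne j$, and let $a=(a_{j,b})_b$. Let $\sP_a$ be the kernel of the chain $Y_t=H^{-1}X_t$. Thus $\sP_a(y,\cdot)$ is the image under $H^{-1}$ of the uniform distribution on the cell containing $H(Sy)$. It is supported within $2\delta$ of $Sy$. It depends only on the coefficients with index in
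\[I(y)=\{b:|b-y|<1/M\}\ \text{ in case (A)},\qquad I(y)=\{b:|b-Sy|<2/M\}\ \text{ in case (B)}.\]

\begin{lemma}\label{cocycle}
There is a random map $\tilde S$, whose law does not depend on $a$, with $\|\tilde S-S\|_{C^2}\le CN^{-1/4}$ and with the following properties. The law $\sQ(y,\cdot)$ of $\tilde S(y)$ has a density of Lipschitz norm at most $CN^{d+1}$, and \eqref{TV} holds with $\epsilon=CN^{-1/4}$.
\end{lemma}

\begin{proof}
At every point $x$, one of the cut-off functions in \eqref{g} equals $1$. So the law of $g_j(x)$ is the convolution of $\sigma^{-d}w(\cdot/\sigma)$ with a probability measure. Its density has Lipschitz norm at most $C\sigma^{-d-1}$, and gradient at most $C/\sigma$ in $L^1$. By Poincar\'e's inequality, any translate of this density is within $C\delta/\sigma$, in $L^1$, of its average over cells.

In case (A), take $\tilde S=S-g_j+\tilde g_j$, where $\tilde g_j$ is an independent copy of $g_j$. Then $\mathbb E\,\sP_a(y,\cdot)$ is the average over cells of $\sQ(y,\cdot)$. All the claims follow from \eqref{scales}.

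In case (B), put $H'=H-g_j$ and
\[\tilde S=(H')^{-1}\circ\big(H'\circ S+\delta(Z-Z')\big),\]
where $Z$ and $Z'$ are independent and uniform on $[0,1)^d$. The maps $H'$ and their inverses are uniformly bounded in $C^3$, and $Z-Z'$ has a Lipschitz density. This gives the bounds on $\tilde S-S$ and on the density of $\sQ(y,\cdot)$.

To prove \eqref{TV}, let $x=Sy$, and let $R$ be the cell containing $H(x)$. The density of $\sP_a(y,\cdot)$ is $N^d|\det DH|\,1_R\circ H$. Replace $H$ in this formula by $\hat H=H'+g_j(x)$. Both densities are supported within $2\delta$ of $x$, where $|H-\hat H|\le2\delta\|Dg_j\|_\infty$. The indicators can thus differ only where $H$ is within this distance of $\partial R$. The determinants differ by at most $C\|Dg_j\|_\infty$. So the replacement costs at most $C\|Dg_j\|_\infty$ in $L^1$.

The new density is that of $(H')^{-1}(H'(x)+\delta(Z-Z''))$, where $Z''$ is the fractional part of $NH(x)$. By the first paragraph, the law of $Z''$ is within $C\delta/\sigma$ of the uniform law in total variation. Now \eqref{scales} gives \eqref{TV}.
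\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The measures $H^{-1}_*\nu$, with $\nu$ an Ulam measure of order $N$, are $\sP_a$-stationary and have density at most $D=(2N)^d$. We apply Theorem \ref{frozen} with
\[n=\lceil(\log N)^2\rceil,\qquad\tau=\log N.\]
We do so for every $L\le N$, and for the real and imaginary parts of every character $e^{2\pi ik\cdot x}$ with $|k|\le N$. The probability that one of these estimates fails is at most $CN^{2d+2}e^{-(\log N)^2/2}$. This holds conditionally on the $g_i$ with $i\ne j$, hence also unconditionally. By the Borel--Cantelli lemma, for almost every $g$ all the estimates hold for all large $N$. Fix such a $g$. No trapping region has been used so far.

Now let $U$ be a trapping region of $T$ with a partially hyperbolic attracting set. The diffeomorphism $H^{-1}$ carries this set, and its Gibbs $u$-states, to those of $S$. It is therefore enough to prove both assertions for $S$ and the measures $\nu\in H_*^{-1}\mathcal U_N$.

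If $I(Y_0)$ meets $I(Y_p)$, then $|X_p-X_0|<2/M$ in case (A), and $|X_{p+1}-X_1|<7/M$ in case (B). Proposition \ref{rec}, applied to $T$ with $\rho=7/M$, gives $\omega_a(\nu)\le3\rho^\beta$. Our choice of $\kappa_j$ ensures that
\begin{equation}\label{beta}
\frac{\log N}{|\log\rho|}\le C\log\log\log N,\qquad\text{and hence}\qquad\rho^\beta\le\exp\big(-(\log N)^{1-o(1)}\big).
\end{equation}
Choose $L=\lceil\rho^{-2\beta/3}\rceil$. The Fourier coefficients of $\nu$ and $\nu\sQ^n$ with $|k|\le N$ then differ by at most $\Delta=C(\log N)^3\rho^{\beta/3}$.

A $1$-Lipschitz function differs from its Fej\'er mean of order $l$ by at most $Cl^{-1/2}$. Therefore $W_1(\nu,\nu\sQ^n)\le C(l^{-1/2}+l^d\Delta)$ for $l\le N$. Taking $l=\lfloor\Delta^{-1/(d+1)}\rfloor$, we obtain
\[W_1(\nu,\nu\sQ^n)\le\Delta_N:=C\Delta^{1/(2d+2)}.\]

From here on, the notation of Subsection \ref{facts} and the constant $\Gamma$ refer to $S$. For large $N$ and $y$ in the support of $\nu$, the density of $\sQ(y,\cdot)$ is supported in $V_0$. The remaining $n-1$ steps of $\sQ^n$ apply independent copies of $\tilde S$, which are nearby maps. Since $\lambda^{-n}N^{d+1}\to0$, Lemmas \ref{LY} and \ref{cocycle} give $\sQ^n\psi(y)\le2K_0[\psi]$. We conclude that
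\begin{equation}\label{key}
\nu(\psi)\le2K_0[\psi]+\Delta_N\Lip\psi\qquad\text{for every Lipschitz }\psi.
\end{equation}
In addition, stationarity and $|Y_{t+1}-SY_t|\le2\delta$ imply
\begin{equation}\label{inv}
|\nu(\psi\circ S)-\nu(\psi)|\le2\delta\Lip\psi.
\end{equation}

To prove (1), let $\Lip\phi\le1$, and let $\phi_k$ be as in (F4). Telescoping \eqref{inv} gives $|\nu(\phi_k)-\nu(\phi)|\le C\Gamma^k\delta$. Apply \eqref{key} to $\pm(\phi_k-\mu(\phi))$ and use (F4). This yields
\[|\nu(\phi)-\mu(\phi)|\le C\vartheta^k+C\Gamma^k(\delta+\Delta_N).\]
As in the proof of statistical stability in \cite{DS}, we balance the two terms. We have $\delta\le\Delta_N$, and the choice $k=\lfloor|\log\Delta_N|/(2\log\Gamma)\rfloor$ gives
\begin{equation}\label{rate}
W_1(\nu,\mu)\le C\Delta_N^{\gamma}
\end{equation}
for some $\gamma>0$. By \eqref{beta}, this proves (1).

To prove (2), let $\nu_\infty$ be an accumulation point. It is $S$-invariant by \eqref{inv}, and \eqref{key} gives $\nu_\infty(\psi)\le2K_0[\psi]$ for all Lipschitz $\psi$. Take $\psi=\frac1k\sum_{i<k}\phi\circ S^i-\phi^*$ and let $k\to\infty$. By (F3), $\nu_\infty(\phi)\le\phi^*$ for every Lipschitz $\phi$, and hence for every continuous $\phi$. The set of Gibbs $u$-states is compact and convex, so by the Hahn--Banach theorem it contains $\nu_\infty$.
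\end{proof}

\section{Applications}\label{sec:app}

\subsection{Mostly contracting attractors}
A partially hyperbolic attracting set is \emph{mostly contracting} if every Gibbs $u$-state has only negative Lyapunov exponents along $E^{cs}$. Such a set need not be uniformly hyperbolic.

\begin{theorem}
Under Hypothesis \ref{hyp}, the following holds almost surely. For each mostly contracting attracting set $\Lambda$ of $T$, every accumulation point of a sequence $\nu_N\in\mathcal U_N$ is a convex combination of physical measures. If all unstable leaves are dense in $\Lambda$, then $\nu_N$ converges to the unique physical measure.
\end{theorem}

\begin{proof}
Ergodic components of Gibbs $u$-states are Gibbs $u$-states. In the mostly contracting case there are finitely many ergodic ones, they are the physical measures, and there is only one if all unstable leaves are dense; see \cite{BV} and \cite[Chapter 11]{BDV}. Now apply Theorem \ref{main}(2).
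\end{proof}

\subsection{Matrices built from test points}
In practice the volumes in \eqref{matrix} are estimated by sampling. Divide each cell into $s_N^d$ equal cubes, and use their centres as test points. Replace $p_{RR'}$ by the proportion of the test points of $R$ that $T$ sends into $R'$.

\begin{theorem}
Fix integers $s_N\ge\log N$. In case \textup{(A)}, Theorem \ref{main} also holds for the stationary vectors of the sampled matrices.
\end{theorem}

\begin{proof}
Let $\pi$ send each point to the centre of its small cube. The chain now chooses $X_{t+1}$ uniformly in the cell containing $T\pi X_t$. Its jumps satisfy $|X_{t+1}-TX_t|\le\delta(1+\Gamma/s_N)\le\frac32\delta$ for large $N$. This is enough for \eqref{inv}, and for Steps 1 and 2 of the proof of Proposition \ref{rec}.

For $\rho=7/M$, the number $\eta$ in Step 3 is at least $(\log N)^{-o(1)}$, by \eqref{beta}. Thus $\Gamma/s_N\le\eta/2$, and each condition in that step has probability at least $(\eta/2)^d$. So Proposition \ref{rec} persists for this $\rho$.

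In Section \ref{sec:proof}, replace $I(y)$ by $I(\pi y)$. The measure $\mathbb E\,\sP_a(y,\cdot)$ is now the average over cells of $\sQ(\pi y,\cdot)$. Choose $b$ whose cut-off function equals $1$ at both $y$ and $\pi y$, and condition on the other coefficients of $\tilde g_j$. The laws of $\tilde S(y)$ and $\tilde S(\pi y)$ are then translates of $\sigma^{-d}w(\cdot/\sigma)$ by vectors at distance $O(\delta)$. They differ by $O(\delta/\sigma)$ in total variation, so \eqref{TV} persists too. The rest of the proof is unchanged.
\end{proof}

\section{Maps of finite smoothness}\label{sec:other}

We let $\kappa_j$ tend to zero only to make $g$ infinitely differentiable. For an integer $r\ge4$, take instead $\kappa_j=1/(4r)$ in \eqref{g}. Then $\|g_j\|_{C^r}\le C2^{-j/4}$, and the law $\mathbb P_r$ of $g$ has compact support in $C^r(\T^d,\R^d)$.

\begin{theorem}
Let $T_0$ be $C^r$, and define $T$ by \textup{(A)} or \textup{(B)}. The following holds for $\mathbb P_r$-almost every $g$. For each hyperbolic attractor of $T$ satisfying \eqref{r}, there is $\gamma>0$ such that
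\[\sup_{\nu\in\mathcal U_N}W_1(\nu,\mu)\le N^{-\gamma}\qquad\text{for all large }N.\]
\end{theorem}

\begin{proof}
The bounds \eqref{scales} still hold, and the proof of Theorem \ref{main} uses at most $r$ derivatives. Now $\rho=7/M$ is comparable to $N^{-1/(4r)}$, so $\beta$ is bounded below. Hence $\Delta_N$ is at most a negative power of $N$, and \eqref{rate} gives the result.
\end{proof}

\begin{remark}
These are almost sure statements. They make no claim about one prescribed map in prescribed coordinates, and they do not say how large $N$ must be. They concern the stationary vectors only, and not the rest of the spectrum of \eqref{matrix}. Finally, the expanding cone field enters through \eqref{dom} and Lemma \ref{LY}, so the proof does not cover H\'enon-like attractors.
\end{remark}

\end{document}
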